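\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\LF}{\mathrm{LF}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\sN}{\mathsf N}
\newcommand{\sW}{\mathsf W}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\title{Scaling limits of diffusion-limited aggregation on tree-weighted planar maps solve the QLE$(2,1)$ equation}
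\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Miller and Sheffield proposed quantum Loewner evolution QLE$(2,1)$ as the scaling limit of diffusion-limited aggregation (DLA) on spanning-tree-weighted planar maps. It is a Loewner chain driven by a boundary Gaussian multiplicative chaos of the unexplored $\sqrt2$-Liouville quantum gravity surface.

We prove that DLA on these maps has subsequential scaling limits, and that every limit solves this equation, with the number of particles converging to quantum natural time. The unexplored surface is a quantum disk, and the cluster grows continuously and has zero quantum area. We show that the quantum natural time QLE$(2,1)$ of Ang and Mithal solves the same equation. For both processes the mass measure of the cluster has Euclidean dimension exactly $3/2$, so the cluster is strictly thicker than SLE$_2$. Uniqueness of the limit remains open. The proof compares DLA with loop-erased random walk one step at a time, and identifies the driving measure from an energy balance for harmonic measure.
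\end{abstract}

\tableofcontents

\section{Introduction}
Diffusion-limited aggregation (DLA) \cite{WS} grows a cluster in a graph by repeatedly releasing a random walk from a target vertex and attaching the edge along which it first reaches the cluster. No description of its scaling limit on $\mathbb Z^2$ is known. Miller and Sheffield \cite{MS} observed that the problem has more structure on a random planar map weighted by its number of spanning trees. There, the region not yet explored by DLA has the same law as the region not yet explored by a loop-erased random walk (LERW).

This led them to a continuum process on Liouville quantum gravity (LQG) with $\gamma=\sqrt2$, called QLE$(2,1)$. It is a subsequential limit of growth by short SLE$_2$ segments started from resampled points. They showed that it solves a Loewner equation driven by a chaos measure of the unexplored surface, and conjectured that it is the scaling limit of DLA. Ang and Mithal \cite{AM} recently constructed a version in quantum natural time. The first of their open problems \cite[Question 7.1]{AM} is to show that DLA converges to it, with time given by the number of particles.

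In this paper we study the scaling limits of DLA itself. We show that they exist along subsequences and that all of them solve the QLE$(2,1)$ equation in quantum natural time.

\subsection{Scaling limits of DLA}
For odd $n$, consider finite planar maps $M$ with a simple boundary cycle of length $n$ and a marked half-edge at an interior vertex $o$, the \emph{target}. Loops and multiple edges are allowed. Give $M$ the weight $16^{-e(M)}\tau(M)$, where $e(M)$ counts non-boundary edges and $\tau(M)$ counts spanning trees with wired boundary. This defines a finite measure $\sN_n$. Let $M^n$ be sampled from its normalization $\sN_n^\#$. Random walk always moves along a uniformly chosen half-edge.

Run DLA on $M^n$ from the boundary cycle until $o$ joins the cluster, and let $nS^n$ be the number of steps. Draw $M^n$ in $\overline\D$ by the Tutte embedding: boundary vertices are spaced on $\T=\partial\D$ according to harmonic measure from $o$, with a uniform rotation, and the embedding is harmonic at interior vertices. Let $K^n_s$ be the cluster after $\lfloor sn\rfloor$ steps, and let $\mu^n_s$ give mass $1/n$ to each vertex added so far. Let $A^n$ give each vertex $a$ the mass $\mathfrak a n^{-2}\deg a$, where the constant $\mathfrak a$ is fixed in Proposition~\ref{prop-input}.

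In the continuum, set $\gamma=\sqrt2$ and $Q=3/\sqrt2$. Let $P_\ell$ be the law of the field of a quantum disk with boundary length $\ell$ and a marked bulk point at $0$; this is $P_{\gamma,0,\ell}$ in \cite{AM}. For a field $\phi$, let $A_\phi$ be its area measure, and let
\[ m_\phi=e^{\phi/\sqrt2}d\theta,\qquad V_\phi=e^{-\phi/\sqrt2}d\theta \]
be the boundary chaos measures. Thus $m_\phi$ is quantum length. Given a decreasing family of simply connected domains $D_s=\overline\D\setminus K_s$ containing $0$, let $g_s:D_s\to\D$ be conformal with $g_s(0)=0$ and $g_s'(0)>0$. Set $\phi_s=\phi\circ g_s^{-1}+Q\log|(g_s^{-1})'|$, and let $\omega_s$ be harmonic measure on $\partial D_s$ from $0$.

\begin{theorem}\label{thm-main}
There is a constant $c_0>0$ such that the following holds. Every sequence of odd $n\to\infty$ has a subsequence, and a coupling with a triple $(\phi,S,(K_s)_{s<S})$, along which in probability
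\[A^n\to A_\phi,\qquad S^n\to S,\qquad K^n_s\to K_s,\qquad \mu^n_s\to\mu_s:=\int_0^s\omega_r\,dr .\]
Measures converge weakly, and clusters converge in Hausdorff distance, uniformly on compact subsets of $[0,S)$. The limit has the following properties.
\begin{enumerate}[(i)]
\item For each $s\ge0$ we have $\P[s<S]=(1+2s)^{-2}$, and given $\{s<S\}$ the law of $\phi_s$ is $P_{1+2s}$.
\item Almost surely $A_\phi(K_s)=0$ for all $s<S$, the map $s\mapsto K_s$ is continuous, and $g_s'(0)\to\infty$ as $s\uparrow S$.
\item Almost surely, for all $s<S$ and $z\in D_s$,
\begin{equation}\label{eq-qle}
g_s(z)=z+c_0\int_0^s\!\int_\T g_r(z)\,\frac{u+g_r(z)}{u-g_r(z)}\,V_{\phi_r}(du)\,dr .
\end{equation}
\end{enumerate}
\end{theorem}

If we reparametrize by capacity, \eqref{eq-qle} says that the driving measure is $e^{-\phi_s/\sqrt2}d\theta$ normalized to be a probability measure. This is the QLE$(2,1)$ equation of \cite{MS}. Property (i) says that the particle count becomes quantum natural time.

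Theorem~\ref{thm-main} does not fully answer \cite[Question 7.1]{AM}. We do not prove uniqueness for \eqref{eq-qle}, so we cannot remove the subsequence or show that the limits of DLA coincide with the processes built in \cite{MS,AM}. We also do not show that the limiting clusters are local sets, which \cite{MS} requires in addition to the equation.

\subsection{Quantum natural time QLE and the dimension of the cluster}
It is left open in \cite[Section 1.2]{AM} whether the process constructed there solves the QLE equation. Our proof covers it for the parameters $(2,1)$.

\begin{theorem}\label{thm-qle}
Every quantum natural time QLE$(2,1)$ of \cite{AM} satisfies (i)--(iii), with the same constant $c_0$.
\end{theorem}

In particular its capacity is absolutely continuous in time, with derivative $c_0V_{\phi_s}(\T)$. Hence it grows continuously, and its time parametrization can be recovered from the unparametrized process. This answers \cite[Questions 7.5 and 7.7]{AM} for these parameters.

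The Euclidean dimension of QLE is unknown \cite{GP-kpz}, and the KPZ formula does not apply because the cluster depends on the field. The equation gives an exact exponent.

\begin{theorem}\label{thm-dim}
Suppose $(\phi,S,K)$ satisfies (i)--(iii). Almost surely, for all $0<s<S$, the measure $\mu_s=\int_0^s\omega_r\,dr$ is carried by a set of Hausdorff dimension $3/2$ and vanishes on all sets of smaller dimension. In particular $\dim K_s\ge3/2$.
\end{theorem}

By comparison, SLE$_2$ has dimension $5/4$ \cite{Bef}, although its complement has the law in (i).

\subsection{Comparison with earlier work}
The one-step identity in law between DLA and LERW is from \cite[Proposition 2.3]{MS}. Gwynne and Pfeffer \cite{GP} used it to find the growth exponent of DLA in graph distance. Mithal \cite{Mit} bounds the internal diameter of DLA on maps satisfying an invariance principle. These works do not identify a limit of the cluster.

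Holden \cite{Hol} and Holden and Yu \cite{HY} proved that tree-weighted maps converge to LQG under several conformal embeddings. The walk in \cite{Hol} ignores edge multiplicities, whereas the identity between DLA and LERW needs them. We therefore start from the invariance principle on the sphere in the recent preprint \cite{OAI}, stated as Theorem~\ref{thm-oai}. It enters Theorems~\ref{thm-main} and~\ref{thm-qle} only through Proposition~\ref{prop-input}. Our random walk estimates follow Lawler, Schramm and Werner \cite{LSW} and Yadin and Yehudayoff \cite{YY}.

\subsection{An energy balance}
Stationarity alone cannot give \eqref{eq-qle}, since SLE$_2$ is also stationary. The capacity added by a DLA particle depends on the microscopic structure of the map, and we must show that this dependence averages out.

We view harmonic measure as a measure on the boundary cycle, and study its logarithmic energy with respect to boundary length. Each step changes this energy in two ways. It inserts new length, which lowers the energy. It also moves harmonic measure towards the new particle, which changes the energy in proportion to the added capacity. If the logarithm is truncated after $N$ scales, both contributions are of order $N$, while the energy itself is $o(N)$. They must therefore balance. Averaging over scales turns the first into $V_\phi$ and the second into a multiple of the driving measure. All errors are sums of nonnegative functions of a single step, so we may estimate them for LERW.

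This balance is analogous to the local energy balance of Duchon and Robert \cite{DR} in turbulence, and to Halsey's electrostatic relation for DLA \cite{Hal}. It yields one inequality in \eqref{eq-qle}. We obtain equality by comparing expectations, a device used in \cite[Section 6]{AM}.

\medskip\noindent\textbf{Outline.}
Section~\ref{sec-prelim} collects facts about the maps and their random walks. Section~\ref{sec-clock} contains the continuum estimates. In Section~\ref{sec-balance} we take subsequential limits and prove the energy balance. Theorems~\ref{thm-main} and~\ref{thm-qle} are proved in Section~\ref{sec-eq}, and Theorem~\ref{thm-dim} in Section~\ref{sec-dim}. Section~\ref{sec-open} lists open problems.

\section{Preliminaries}\label{sec-prelim}

\subsection{Notation and Liouville fields}
We identify points of $\T$ with angles and write $\lambda$ for the uniform probability measure. Let
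\[P(z,u)=\frac{1-|z|^2}{|u-z|^2},\qquad \fp(\theta)=\frac1{2\sin^2(\theta/2)} .\]
Let $h$ be the free boundary Gaussian free field on $\D$ with mean zero on $\T$. Define $\LF$ and $\LF'$ as the laws of
\[h-\gamma\log|z|+c\qquad\text{and}\qquad h-\gamma\log|z|+\gamma\log|z-1|+c,\]
where $c$ has density $e^{-c/\sqrt2}$ and $e^{-\sqrt2c}$ respectively. Write $L=m_\phi(\T)$. Then $\LF=C\int_0^\infty\ell^{-2}P_\ell\,d\ell$. By Girsanov's theorem, sampling $\phi$ from $\LF$ and $u$ from $V_\phi$, and rotating $u$ to $1$, gives $2\pi\LF'$. See \cite[Section 2.4]{AM}.

We use the standard moment bounds for chaos measures \cite{BP}. For arcs $I$ and all real $p<2$,
\begin{equation}\label{eq-mom}
\E[m_h(I)^p]\asymp\E[V_h(I)^p]\asymp|I|^{3p/2-p^2/2}.
\end{equation}
For the measure $|1-e^{i\theta}|m_h$ and an arc ending at $1$, the exponent is $5p/2-p^2/2$. Products of such powers over separated arcs are integrable, since the covariance between the arcs is bounded.

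\begin{lemma}\label{lem-field}
Let $\phi\sim P_\ell$ and $\tilde\phi\sim P_{\ell'}$ be coupled with a random injective holomorphic $f:\D\to\D$ fixing $0$. If $f_*A_{\tilde\phi}=A_\phi$ on $f(\D)$, then $\tilde\phi=\phi\circ f+Q\log|f'|$.
\end{lemma}
\begin{proof}
We use the reconstruction of the field from its measure in \cite{BSS}. The function $\gamma^{-1}\log A_\phi(B(z,\eps))-Q\log\eps$ differs from the circle average of $\phi$ by a local functional whose correlations decay with $|z-z'|/\eps$. It converges in probability in $H^{-1}_{\rm loc}(\D\setminus\{0\})$ to $\phi$ plus a universal constant. Choose $\eps_i\to0$ along which this holds a.s.\ for $\tilde\phi$, and for $\phi$ with the radii $q\eps_i$ for every rational $q>0$.

Let $\psi\ge0$ be a test function supported away from $0$ in a set where $q_-<|f'|<q_+$. There, $f(B(z,\eps))$ lies between the balls of radii $q_\pm\eps$ about $f(z)$ for small $\eps$. So $(\tilde\phi,\psi)$ lies between the two numbers $(\phi\circ f+Q\log q_\pm,\psi)$. Partitions of unity give the claim off $0$, and no nonzero element of $H^{-1}_{\rm loc}$ is supported at a point.
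\end{proof}

\subsection{DLA and loop-erased random walk}
For $b\in\{1,2,\dots,\infty\}$ we define \emph{$b$-DLA} as follows. Every $b$ steps, sample a new LERW from $o$ to the current cluster. Add its edges one at a time, starting from the cluster. Thus $1$-DLA is DLA, and $\infty$-DLA traces a reversed LERW.

If $o$ has not been reached after $j$ steps, let $R_j$ be the map obtained by cutting along the $j$ added edges. Its boundary is a simple cycle of length $n+2j$. Let $(x_j,v_j)$ be the next edge added, with $x_j$ on the boundary.

\begin{lemma}\label{lem-cut}
The law of $(R_j,x_j,v_j)$ does not depend on $b$. The map $R_j$ is defined with probability $16^{-j}|\sN_{n+2j}|/|\sN_n|$, and then has law $\sN^\#_{n+2j}$. Given $R_j$ alone, $(x_j,v_j)$ is distributed as the last edge of a walk from $o$ stopped at the boundary.
\end{lemma}
\begin{proof}
This is the argument of \cite[Proposition 2.3]{MS}. Decorate $M$ with a wired spanning tree, so that the pair has weight $16^{-e(M)}$. Let $(x,v)$ be the edge by which the branch from $o$ reaches the boundary. If $v\ne o$, cutting along it gives a tree-decorated map with two more boundary edges and one fewer other edge. This is a bijection: its inverse glues the two boundary edges at the end of the branch from $o$. By Wilson's algorithm the branch is a LERW, which proves the claims for $b=\infty$. After each step the tree is uniform given the cut map, so resampling it does not change their joint law.
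\end{proof}

\subsection{Random walk estimates}
\begin{definition}
Consider a sequence of maps drawn without crossings in $\overline\D$, with boundary cycle $\T$ and with $o$ at $0$. It is \emph{Brownian} if the face diameters tend to $0$ and the walk stopped at $\T$ converges to Brownian motion modulo time change, uniformly in the starting vertex. On the sphere we use the same definition, stopping the walk on exiting an arbitrary fixed ball.
\end{definition}

\begin{lemma}\label{lem-slit}
Cut the maps of a Brownian sequence along subgraphs $H^n$ with connected complement, which stay at distance at least $r>0$ from $o$. In the disk assume $H^n$ is connected and contains $\T$. On the sphere assume it is a tree of diameter at least $r$. Draw the cut maps in $\overline\D$ using conformal maps which send $o$ to $0$. The resulting sequence is Brownian.
\end{lemma}
\begin{proof}
By the Beurling estimate, a curve of diameter $\eta$ in the slit domain has an image of diameter $O(\sqrt\eta)$. In particular faces remain small. Couple the walk with Brownian motion to within $\eta'\ll\eta$. Until the Brownian motion comes within $\eta$ of $H^n$, the two images are $O(\sqrt{\eta'})$ apart. After that time, with probability tending to $1$ as $\eta\to0$, both paths reach $\T$ or make a loop crossing $H^n$ before travelling distance $\sqrt\eta$. So their remaining parts have small images.
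\end{proof}

Since $H^n$ is arbitrary, the estimates below hold uniformly over such subgraphs. For a map $R$, let $\omega^a$ be the hitting distribution of the boundary from $a$, and let $\omega=\omega^o$. Let $G(a,a')$ be the expected number of visits to $a'$ before this hit, divided by $\deg a'$. It is symmetric. Let $\sigma(R)\log2$ be the maximum of $G(a,o)$ over vertices $a$ of modulus at least $1/2$ in the Tutte embedding. These quantities depend only on the map.

\begin{lemma}\label{lem-pot}
For a Brownian sequence the following hold uniformly. Here $a,a'$ range over compact subsets of $\D$, $y$ is a boundary vertex with $\omega(y)>0$, and $v$ is an interior vertex adjacent to the boundary with $G(o,v)>0$.
\begin{enumerate}[(a)]
\item $\omega\to\lambda$, and the Tutte embedding is within $o(1)$ of a rotation of the given embedding.
\item $G(a,a')/\sigma\to\log|(1-\bar aa')/(a-a')|$ away from the diagonal.
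\item $G(a,v)/G(o,v)=P(a,v/|v|)+o(1)$ and $\omega^a(y)/\omega(y)=P(a,y)+o(1)$. These ratios stay bounded for all vertices $a$ at distance at least $r$ from $v$ and $y$ respectively.
\item If $|y-v|\ge r$, then $\omega^v(y)\ge(1-o(1))\,\sigma^{-1}G(v,o)\,\fp(\arg(y/v))\,\omega(y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is immediate. Let $F\ge0$ be discrete harmonic in a ball. By the maximum principle, from any vertex $a$ there is a path to the edge of the ball on which $F\ge F(a)$. A walk started close to $a$ hits this path with probability close to $1$. This gives Harnack's inequality and equicontinuity at macroscopic scales, and limits of such functions are harmonic. Hence every subsequential limit of $G(\cdot,a')/\sigma$ is a multiple of the Green function of $\D$. The multiple is $1$ for $a'=o$ by the choice of $\sigma$, and for all $a'$ by symmetry. This proves (b).

For (c), let $F=G(\cdot,v)/G(o,v)$ and $|a-v|\ge r$. There is a path from $a$ to $v$ on which $F\ge F(a)$. The walk from $o$ hits it with probability at least $c(r)$. Indeed, either the path has a macroscopic piece away from $\T$, or it crosses a sector of a thin annulus along $\T$, which the walk may cross radially. Since $F(o)=1$, we get $F(a)\le1/c(r)$. So every limit of $F$ is positive and harmonic, equals $1$ at $0$, and vanishes continuously on $\T$ away from $\lim v$. It is therefore the Poisson kernel. Summing over the neighbours $v$ of $y$ gives the second ratio.

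For (d), suppose $v\to u$. Start the walk at $v$, and let $X$ be its first position in $\{|z|\le1-\eta\}$, on the event that there is one. Then $G(v,a)=\E[G(X,a)]$ for $|a|<1-\eta$, where the expectation is restricted to this event. Divide by the same identity for $a=o$, and let $n\to\infty$ and then $\eta\to0$. By (b) and (c), every limit of the conditional law of $X$ has Poisson integral $P(\cdot,u)$, so it is $\delta_u$. Finally $\omega^v(y)\ge\E[\omega^X(y)]$, and $P(z,y)/\log(1/|z|)\to\fp(\arg(y/u))$ as $z\to u$.
\end{proof}

\begin{lemma}\label{lem-lerw}
For a Brownian sequence in the disk, the reversed LERW from $o$ converges uniformly, modulo time change, to radial $\SLE_2$ from a uniform point. If it is conditioned to start from $y_n\to u$, it converges to radial $\SLE_2$ from $u$.
\end{lemma}
\begin{proof}
The first claim is \cite[Theorem 1.1]{YY}. It is stated there for rescalings of one graph, but the proof uses only planarity and the convergence of the walk. For the second, compare the walk conditioned to exit at $y_n$ with the walk conditioned to exit in a short arc around $u$. By Lemma~\ref{lem-pot}(c), the two can be coupled with high probability until they reach $\{|z|=1-\eta\}$, which they do near $u$. There the conditioning harmonic functions are large, while they are bounded away from $u$. So with high probability neither walk travels far after first coming close to $u$. Hence the loop-erasures are close. Now let the arc shrink.
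\end{proof}

\subsection{Scaling limit of the maps}
\begin{theorem}[\cite{OAI}]\label{thm-oai}
Sample a rooted planar map with $E$ edges with probability proportional to its number of spanning trees. Equip it with its rescaled graph distance, its normalized degree measure, and the conditional law of the random walk started from that measure and sped up by $E$. As $E\to\infty$, this measured metric space and path law converge jointly in law to the unit area $\sqrt2$-quantum sphere, with its LQG metric and area measure, and the law of its stationary Liouville Brownian motion.
\end{theorem}

\begin{proposition}\label{prop-input}
We have $|\sN_n|\sim C4^nn^{-2}$. For a suitable $\mathfrak a$, the maps $M^n$ can be drawn and coupled so that a.s.\ they form a Brownian sequence, $A^n\to A_\phi$, and the measure giving mass $1/n$ to each boundary edge converges to $m_\phi$, where $\phi\sim P_1$. Jointly, the path of $\infty$-DLA with step $j$ at time $j/n$ converges uniformly, with its duration, to an independent radial $\SLE_2$ from a uniform point, parametrized by quantum length.
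\end{proposition}
\begin{proof}
Realize the convergence in Theorem~\ref{thm-oai} almost surely, with the limit embedded in the Riemann sphere. Each vertex then has an approximate position. Since the LQG metric induces the usual topology, every curve is shadowed by a path of the map.

\medskip\noindent\textbf{Step 1: Drawing the map.}
Fix a $3$-connected cubic graph $H$ on the sphere with faces of diameter at most $\delta$. Shadow the middle parts of its edges by disjoint paths, and join them by tripods near its vertices. This gives a subdivision of $H$ in the map. By Whitney's theorem, its planar embedding is that of $H$ up to reflection. Reflections are harmless because both laws are mirror symmetric. Draw the map so that this subdivision lies on $H$.

A vertex whose approximate position is more than $2\delta$ from a face of $H$ is joined to a distant part of the subdivision by a path avoiding the boundary of that face. So it is not drawn in that face. Letting $\delta\to0$ slowly, all vertices are drawn within $o(1)$ of their approximate positions, and the faces are small.

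\medskip\noindent\textbf{Step 2: The sequence is Brownian.}
The walk started from the degree measure conditioned on a small ball is close to Brownian motion, modulo time change. The path argument in Lemma~\ref{lem-pot} then shows that a bounded harmonic function on a larger ball is close, at every vertex of the small ball, to its average there. So exit distributions from balls converge uniformly in the starting vertex. Iterating exits from small balls gives convergence modulo time change.

\medskip\noindent\textbf{Step 3: The length of LERW.}
Let $z_1$ be the root vertex, and sample $z_2,z_3,\dots$ from the degree measure. Run Wilson's algorithm rooted at $z_1$. Apply Lemmas~\ref{lem-slit} and~\ref{lem-lerw} to each branch; for the first, condition on an initial piece of small diameter at $z_1$. The subtree spanned by $z_1,\dots,z_i$ converges to a whole-plane $\SLE_2$ with successive radial $\SLE_2$ branches, independent of the field given the marked points. These are the branches of the tree traced by space-filling $\SLE_8$ \cite{LSW,HS}. By mating of trees on the sphere \cite{DMS,MS-sphere}, quantum length makes this tree a Brownian continuum random tree with uniform leaves $z_i$.

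By Mullin's bijection \cite{Mul}, the discrete tree with distances multiplied by a constant times $E^{-1/2}$ also converges to a Brownian continuum random tree with uniform leaves. In a joint subsequential limit, the subtrees spanned by $z_1,\dots,z_i$ have the same combinatorial shape in the two trees for every $i$. These shapes determine all distances between leaves and branch points, by the almost sure convergence of R\'emy's algorithm \cite{CH}. So the two metrics agree. Branch points are dense on the first branch, so its rescaled length parametrization converges to quantum length.

\medskip\noindent\textbf{Step 4: From the sphere to the disk.}
A map with boundary length $1$ is a map on the sphere with a marked corner. By Mullin's formula, $\sN_1$ gives mass $\sim CE^{-2}$ to maps with $E$ edges. By Lemma~\ref{lem-cut}, for $n=1+2j$ we obtain $16^{-j}\sN_n$ from $\sN_1$ by cutting along the first $j$ steps of the branch to $o$, when it is longer than $j$. The ranges $E>n^2/\eps$ and $E<\eps n^2$ contribute $O(\eps n^{-2})$; for the latter, use the sub-Gaussian tail of the height of a uniform plane tree.

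Choose $\mathfrak a$ so that tree distance divided by $n$ converges to quantum length. By Step 3, $n^2\sN_1$ restricted to branches longer than $j$ converges to a multiple of the two-pointed quantum sphere with an independent whole-plane $\SLE_2$ of length greater than $1/2$. This gives the asymptotics of $|\sN_n|$. Cutting along the whole curve gives a quantum disk with two boundary arcs of equal length \cite[Theorem 2.4]{AHS}. So cutting along the initial segment of length $1/2$ gives the welding in \cite[Proposition 3.8]{AM}, due to \cite{AY}, which is $P_1$ with an independent radial $\SLE_2$. Lemma~\ref{lem-slit} and the convergence of the parametrized curve give the remaining claims.
\end{proof}

\section{The capacity clock and averaging over scales}\label{sec-clock}
In this section $\phi\sim P_1$, and we explore it by an independent radial $\SLE_2$ from a uniform point, parametrized by quantum length. Write $S$ for the duration, $u_s\in\T$ for the image of the tip, and $t(s)=\log g_s'(0)$. Property (i) holds by \cite[Proposition 3.2]{AM}, Lemma~\ref{lem-cut} and Proposition~\ref{prop-input}. Define
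\[I(\phi)=\int\log(1/|z|)\,A_\phi(dz),\qquad J(\phi,u)=\int P(z,u)\,A_\phi(dz).\]
By the Loewner equation $dI(\phi_s)=-J(\phi_s,u_s)\,dt(s)$, and $I(\phi_s)\to0$ as $s\uparrow S$. Hence
\begin{equation}\label{eq-I}
1-e^{-I(\phi)}=\int_0^Se^{-I(\phi_s)}J(\phi_s,u_s)\,dt(s).
\end{equation}

\subsection{The field at a capacity-typical time}
\begin{proposition}\label{prop-palm}
There is $c_0\in(0,\infty)$ such that, for all $F\ge0$ invariant under simultaneous rotation of the field and the point,
\[\E\int_0^SF(\phi_s,u_s,s)\,dt(s)=c_0\,\E\int_0^S\!\int_\T F(\phi_s,u,s)\,V_{\phi_s}(du)\,ds .\]
\end{proposition}
\begin{proof}
\textbf{Step 1: Stationarity.}
In this proof, sample the field from $\LF$ and start the curve at $1$. Let $\phi^t$ be the field at capacity time $t$ with the tip mapped to $1$, and let $\ell(t)$ be the quantum length of the curve. By (i), scaling and the Markov property of SLE, cutting for quantum time $s$ maps $\LF\times\SLE$, restricted to survival, to $\LF|_{L>2s}\times\SLE$.

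Consider the law of $(\phi^t,\ell(t))$ under $\LF\times\SLE\times dt$. It is $\sigma$-finite by \eqref{eq-I}, and it is invariant under shifts of the second coordinate $r$ within $0<r<L/2$. So it equals $\Pi(d\phi)\,dr$ on this region, for a measure $\Pi$. It suffices to show that $\Pi$ is a multiple of $\LF'$, since we can then disintegrate over the initial length $L-2r$.

Adding a constant $c$ to the field multiplies the density of $\LF$ by $e^{-c/\sqrt2}$ and lengths by $e^{c/\sqrt2}$. So $\Pi$ scales by $e^{-\sqrt2c}$, as $\LF'$ does. By uniqueness of conformal welding \cite{She}, the last piece of the curve of length $r$ is a function of $(\phi^t,r)$. It shrinks to the point $1$ as $r\to0$.

\medskip\noindent\textbf{Step 2: Finiteness.}
Fix a radial test function $\psi_0$ with integral $1$, and call $\{|(\phi,\psi_0)|\le k\}$ the $k$-slab. If a slit has capacity at most $1$ and its two sides are mapped to an arc $\mathcal J$, then it reaches depth $O(\lambda(\mathcal J))$. Its capacity is the integral over $\mathcal J$ of $\log(1/|g^{-1}|)$, so is $O(\lambda(\mathcal J)^2)$.

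Let $\mathcal J_s$ be the arc of quantum length $s$ on each side of $1$. Start from a $\Pi$-typical field in the $1$-slab, with past length $r\le s$. With probability tending to $1$ as $s\to0$, the curve survives to length $s$, its capacity is then at most $1$, and the field is then in the $2$-slab. By Fatou's lemma and Step 1,
\[\Pi[1\text{-slab}]\le C\liminf_{s\to0}s^{-1}\LF[\lambda(\mathcal J_s)^2;\ 2\text{-slab}].\]
Now $(h,\psi_0)$ is independent of $m_h$, and $\E[1/m_h([0,x])]\le Cx^{-2}$ by \eqref{eq-mom}. So the integral of the expression on the right against $ds/s$ over $[\delta,1]$ is at most $C\int_0^{2\pi}x\min(x^{-2},\delta^{-1})\,dx=O(\log(1/\delta))$. Thus slabs have finite $\Pi$-measure.

\medskip\noindent\textbf{Step 3: Identification.}
We use shift covariance, as in Shamov's characterization of chaos measures \cite{Sha}. Let $\psi$ be a test function with integral $0$, and let $f$ be the covariance of $h$ with $(h,\psi)$. The Cameron--Martin formula reads $\LF[e^{(\phi,\psi)}H(\phi)]=C_\psi\LF[H(\phi+f)]$. Apply it, with the curve fixed, to
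\[H=s^{-1}F(\phi^0)\int_0^\infty\one_{\ell(t)\le s}\,w(\phi^t)\,dt .\]
Here $F$ is a compactly supported continuous function of $((\phi,\psi_0),(\phi,\psi))$, and $w$ is a continuous cutoff to a large slab. Adding $f$ multiplies the length of a short curve by $e^{f(1)/\sqrt2}(1+o(1))$. As $s\to0$, Steps 1 and 2 and dominated convergence give
\[\Pi[e^{(\phi,\psi)}F(\phi)]=C_\psi e^{-f(1)/\sqrt2}\,\Pi[F(\phi+f)].\]
The same identity holds for $\LF'$. Together with the scaling in Step 1, it determines the Laplace transform of $\phi-(\phi,\psi_0)$ on a slab. So $\Pi$ is a multiple of $\LF'$.
\end{proof}

\subsection{Two laws of large numbers}
A \emph{state} is a circle of circumference $L\ge1$, with arclength distance $d$, a probability measure $\omega$ and a marked point $x$. States are topologized by $L$ and the weak topology for $\omega$ in arclength coordinates from $x$. A pair $(\phi,u)$ defines a state: the circle is $\T$ measured by $m_\phi$, with $\omega=\lambda$ and $x=u$.

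Let $\theta(y)$ be $\pm2\pi$ times the $\omega$-mass of the closed arc from $x$ to $y$, in the direction of smaller mass. Define
\[B=\int d(x,y)\,\omega(dy),\quad \zeta^\eps=\int_{|\theta(y)|>\eps}d(x,y)\,\fp(\theta(y))\,\omega(dy),\quad \Gamma=\int\min_{i<j\le4}d(y_i,y_j)\,d\omega^{\otimes4},\]
and $\zeta=\zeta^0$. A \emph{cutoff} $\rho$ is a Lipschitz function of $\Gamma$ with values in $[0,1]$ which vanishes near $0$. Note that $\Gamma$ does not depend on $x$, that $\Gamma\le2B$, and that $\zeta^\eps\ge(B-L\eps)/2$. So for bounded $L$ and small $\eps$, $\zeta^\eps$ is bounded below on the support of $\rho$. For a function $F$ of the state and $T>0$, set
\[\Pi_T[F]=c_0\,\E\int_0^{T\wedge S}\!\int_\T F(\phi_s,u)V_{\phi_s}(du)\,ds=C\,\LF'[F;\ 1<L<1+2T].\]

Let $\varpi_N:\R_+\to[0,1]$ be smooth, supported in $[e^{-N},1/4]$, and equal to $1$ on $[2e^{-N},1/8]$. Our truncated logarithmic kernel is
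\[k_N(d)=\frac1N\int_d^\infty\varpi_N(r)\,\frac{dr}r .\]
It takes values in $[0,1]$ and tends to $0$ for each $d>0$. For a function $\chi$ on $\T$, define
\begin{align*}
\Psi^\eps_N[\chi]&=\iint_{|\theta(y)|>\eps}\big(k_N(d(x,y'))-k_N(d(y,y'))\big)\chi(\theta(y'))\,\fp(\theta(y))\,\omega(dy)\,\omega(dy'),\\
\Sigma_N[\chi]&=-2\iint k_N'(d(y,y'))\,\lambda([y,y'])\,\chi(y)\,\lambda(dy)\,\lambda(dy').
\end{align*}
The first is defined for any state and the second for a field. Here $[y,y']$ is the arc which is shorter for $d$. Write $\Psi_N=\Psi^0_N$. Suprema over $\chi$ are over functions with sup norm and Lipschitz constant at most $1$.

\begin{lemma}\label{lem-lln}
There are $c_1\in\R$, $c_2>0$ and a sequence $N\to\infty$ along which, for all $T$ and all cutoffs $\rho$,
\[\Pi_T\Big[\rho\sup_\chi|\Psi_N[\chi]-c_1\chi(0)|\Big]\to0,\qquad \E\int_0^{T\wedge S}\rho\sup_\chi|\Sigma_N[\chi]-c_2V_{\phi_s}(\chi)|\,ds\to0 .\]
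\end{lemma}
\begin{proof}
\textbf{Step 1: Reduction to a fixed additive constant.}
The two quantities are integrals under $\LF'$ and $\LF$ over $\{1<L<1+2T\}$. Suppose $\rho$ vanishes for $\Gamma\le a$. Divide $\T$ into $k$ equal arcs, and call an arc heavy if its length is at least $a/4k$. If there are no four pairwise non-adjacent heavy arcs, then three blocks of three arcs cover all heavy arcs. Four uniform points avoid these blocks except with probability $36/k$, and then two of them are within distance $a/4$. So $\Gamma\le a/4+36L/k<a$ for large $k$.

Thus $\rho\neq0$ forces four separated heavy arcs. For a fixed value $c$ of the additive constant, this has probability at most $C\min(1,e^{7c/\sqrt2})$, by the moments of order $7/4$. We will show that for fixed $c$ both suprema tend to $0$ in $L^{3/2}$, with norms at most $C(1+|c|)$ and $C(1+|c|)e^{-c/\sqrt2}$ respectively. H\"older's inequality then bounds both integrands in $c$ by $C(1+|c|)e^{-\sqrt2c}\min(1,e^{7c/(3\sqrt2)})$, which is integrable. Dominated convergence gives the lemma.

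\medskip\noindent\textbf{Step 2: The functional $\Psi_N$.}
Here $m=e^{c/\sqrt2}|1-e^{i\theta}|m_h$. In the coordinate $\xi=2\tan(\theta/2)$, the measure $m$ is a random constant times a smooth positive density times $\hat m=|\xi|e^{\hat h/\sqrt2}d\xi$, where $\hat h$ is the free boundary field on the half-plane. Modulo multiplicative constants, $\hat m$ is stationary and ergodic under dilations. Write
\[\Psi_N[\chi]=\frac1N\int\chi(\theta')Y_N(\theta')\frac{\lambda(d\theta')}{|\theta'|},\qquad Y_N(\theta')=N|\theta'|\int\big(k_N(d(0,\theta'))-k_N(d(\theta,\theta'))\big)\fp(\theta)\,\lambda(d\theta).\]
Since $Nk_N$ is $1$-Lipschitz in $\log d$, the difference of kernels times $N$ is bounded by $|\log(d(\theta,\theta')/d(0,\theta'))|$. For $|\theta|\le|\theta'|/2$, this is at most
\[m([0,\theta])\big/\min\big(m([3\theta'/4,\theta']),\,m([\theta',5\theta'/4])\big).\]
By scaling and the moment bounds, this ratio has $L^{7/4}$ norm $O(|\theta/\theta'|^{3/2})$. For $|\theta|>|\theta'|/2$ the logarithm has norm $O(1+|\log(|\theta-\theta'|/|\theta'|)|)$, with $|\theta-\theta'|$ the distance on $\T$. Hence $Y_N(\theta')$ is bounded in $L^{7/4}$, uniformly in $N$, $\theta'$ and $c$. In particular, replacing $\chi$ by $\chi(0)$ costs $O(1/N)$.

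Put $|\theta'|=e^{-i}$ and fix $\eta>0$. By the moment bounds, $m([-r,r])=r^{5/2+o(1)}$, with polynomially small probability of any fixed deviation in the exponent. For $\eta N\le i\le(2/5-\eta)N$, the truncation of the logarithm is therefore inactive with high probability whenever $\theta/\theta'$ is fixed. By dominated convergence, $Y_N(\pm e^{-i})$ is uniformly close in $L^{3/2}$ to the corresponding untruncated functional of $\hat m$. That functional is stationary and ergodic in $i$.

For $i\ge(2/5+\eta)N$, choose $r=e^{-(1-\eta')i}$ with $\eta'$ small. Except with probability $e^{-\eta''i}$ we have $m([-r,r])<e^{-N}$, and then only $|\theta|>r$ contributes to $Y_N$. So $\|Y_N\|_{3/2}$ decays exponentially in $i$. The other values of $i$ contribute $O(\eta)$. The ergodic theorem now gives $\Psi_N[1]\to c_1$ in $L^{3/2}$. Changing $c$ shifts the relevant range of $i$ by $O(|c|)$, which gives the norm bound.

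\medskip\noindent\textbf{Step 3: The functional $\Sigma_N$.}
Take $c=0$ first. With $I_\theta=[\theta,\theta+\eps]$, set
\[\Xi_\eps[\chi]=\eps^2\int\frac{\chi(\theta)}{m(I_\theta)}\,d\theta ,\]
and define $\Xi^N_\eps$ by inserting the factor $\varpi_N(m(I_\theta))$. Then $\Sigma_N[\chi]=CN^{-1}\int_0^{2\pi}\Xi^N_\eps[\chi+\chi(\cdot+\eps)]\,d\eps/\eps$. By \eqref{eq-mom}, $\E\,\Xi_\eps[1]\asymp1$. We claim that $\Xi_\eps[1]$ is bounded in $L^{7/4}$ and that
\begin{equation}\label{eq-xi}
\Xi_\eps[\chi]-(2\pi)^{-1}\E\,\Xi_\eps[1]\;V(\chi)\to0\quad\text{in }L^{3/2}.
\end{equation}

Up to an independent additive Gaussian constant, $h/\sqrt2$ on $\T$ has a white noise decomposition $X_t+X^t$ into independent stationary fields \cite{AJKS}. The field $X_t$ has variance $\mathsf v=t+O(1)$ and increment variance $O(e^t|\theta-\theta'|)$, and $X^t$ has range of dependence $O(e^{-t})$. Let $m^t$ be the chaos of $X^t$, and take $e^{-t}=k\eps$ with $k$ large and fixed. Jensen's inequality gives
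\[\frac1{m(I_\theta)}\le m^t(I_\theta)^{-2}\int_{I_\theta}e^{-X_t+\mathsf v/2}\,dm^t .\]
The ratio of the two sides is at most the exponential of the oscillation of $X_t$ on $I_\theta$. Integrating in $\theta$, we bound $\Xi_\eps[1]$ by $\int e^{-X_t-\mathsf v/2}dZ$, with an error whose mean tends to $0$ as $k\to\infty$, uniformly in $\eps$. The same replacement works for $\Xi_\eps[\chi]$.

Here $Z$ is a stationary random measure determined by $X^t$, with range $O(e^{-t})$. Its mass on an arc of length $e^{-t}$, multiplied by $e^t$, has bounded moments of all orders. Condition on $X_t$ and apply the von Bahr--Esseen inequality \cite{vBE} to these arcs. For $1<p<2$,
\[\E\Big|\int\chi e^{-X_t-\mathsf v/2}\,d(Z-\E Z)\Big|^p\le C_ke^{t(1-p+p(p-1)/2)}\to0 .\]
Since $e^{-X_t-\mathsf v/2}d\theta\to V$ in $L^p$, this gives the $L^{7/4}$ bound and \eqref{eq-xi} in $L^1$. Interpolation gives it in $L^{3/2}$.

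By \eqref{eq-mom} with $p$ near $-1$, under the weight $1/m(I_\theta)$ we have $m(I_\theta)=\eps^{5/2+o(1)}$, again with polynomially small deviation probabilities. So $\Xi_\eps-\Xi^N_\eps$ is uniformly small in $L^1$ for $e^{-(2/5-\eta)N}\le\eps\le e^{-\eta N}$, and $\Xi^N_\eps$ is polynomially small in $\eps$ for $\eps\le e^{-(2/5+\eta)N}$. By interpolation the same holds in $L^{3/2}$. Choose a subsequence along which the average of $\E\,\Xi_\eps[1]$ over $0\le\log(1/\eps)\le2N/5$ converges. This proves the claim for each $\chi$, and finite nets give the supremum. A general $c$ multiplies $\Xi_\eps$ and $V$ by $e^{-c/\sqrt2}$ and shifts the range of scales by $O(|c|)$.
\end{proof}

\section{Subsequential limits and the energy balance}\label{sec-balance}
We consider $b_n$-DLA with $b_n=o(n)$, using the drawings of Proposition~\ref{prop-input} rotated by an independent uniform angle. We draw $R_j$ in $\overline\D$ by the normalized conformal map of the complement of the cluster.

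\subsection{Stationarity of the limit}
By Lemma~\ref{lem-cut} and Proposition~\ref{prop-input}, $\P[S^n>s]\to(1+2s)^{-2}$. The inverse conformal maps form a normal family. So along a subsequence we can couple the processes such that $A^n\to A_\phi$, $S^n\to S$, and the inverse maps at rational times converge locally uniformly, possibly to $0$. Extend the limit by right-continuity to a decreasing family $D_s$. Call $s$ \emph{regular} if a.s.\ $s\ne S$ and the limit is continuous at $s$. All but countably many $s$ are regular, and by monotonicity the maps converge at regular times.

\begin{lemma}\label{lem-limit}
Let $s$ be regular. On $\{s<S\}$, the limit map is not $0$, and $A_\phi(K_s)=0$. The conditional law of $\phi_s$ is $P_{1+2s}$, and the boundary measure of $R_{\lfloor sn\rfloor}$ converges in probability to $m_{\phi_s}$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem-cut}, Proposition~\ref{prop-input} applies to $R_{\lfloor sn\rfloor}$. So the walk from $o$ has a macroscopic chance of surrounding a macroscopic area before it hits the boundary. If the cluster approached $0$, the walk would instead be stopped in a vanishing neighbourhood of $0$, which has vanishing area. So the limit is not $0$.

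By Lemmas~\ref{lem-slit} and~\ref{lem-pot}(a), our drawing of $R_{\lfloor sn\rfloor}$ is close to its Tutte embedding, and its law is rotation invariant. So in any joint subsequential limit its area and boundary measures are those of a field $\tilde\phi\sim P_{1+2s}$. On compact subsets of $\D$ we have $A_{\tilde\phi}=(g_s)_*A_\phi$. The total masses agree, so $A_\phi(K_s)=0$. By Lemma~\ref{lem-field}, $\tilde\phi=\phi_s$. Since this is a function of the coupled limit, the convergence holds in probability.
\end{proof}

\subsection{One step of the growth}
Consider a step which cuts $R$ along $(x,v)$, with $v\ne o$, and produces $R'$. Primes refer to $R'$. The step has a state: the boundary of $R$ with edges of length $1/n$, harmonic measure $\omega$, and marked point $x$. Let $\pi:\partial R'\to\partial R$ collapse the two new edges to $x$. Define
\[\fe=\omega'(v)\,\omega^v,\qquad \sW=\int d(x,y)\,\fe(dy),\qquad \kappa=\frac{\omega'(v)\,G(v,o)}{\sigma(R)},\qquad q(a)=\frac{G(a,v)}{G(o,v)} .\]
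The measure $\fe$ is the harmonic measure which the step moves to the new particle, and $\kappa$ is the discrete capacity increment. Splitting a walk at its first visit to $v$ gives
\begin{equation}\label{eq-step}
\pi_*\omega'^{\,a}-\omega^a=q(a)\big(|\fe|\delta_x-\fe\big),\qquad G(a,o)-G'(a,o)=\sigma\kappa\,q(a).
\end{equation}
Let $\kappa^\eps$ be the largest number in $[0,\kappa]$ such that $\fe(y)\ge\kappa^\eps\fp(\theta(y))\,\omega(y)$ whenever $|\theta(y)|>\eps$. Thus $\kappa^\eps\zeta^\eps\le\sW$. The quantities $|\fe|,\sW,\kappa,\kappa^\eps$ depend only on $(R,x,v)$, and not on the drawing.

Fix a regular $s$ and work on $\{s<S\}$. Lemma~\ref{lem-pot} applies uniformly to the steps $j\le sn$. For these,
\begin{equation}\label{eq-good}
|\fe|\to0,\qquad \kappa^\eps\ge(1-o(1))\kappa ,
\end{equation}
and $q(a)$ and $d\omega^a/d\omega$ are given by Poisson kernels up to $o(1)$.

Also $\sigma(R_j)/\sigma(R_0)\to1$. Indeed, the difference of the Green functions of $R_0$ and $R_j$ with pole $o$ is harmonic in $R_j$, so it lies between $0$ and $C\sigma(R_0)$. By Lemma~\ref{lem-pot}(b), the two logarithmic singularities must then have the same coefficient. So if $a$ is a vertex nearest to $z\in D_s\setminus\{0\}$, summing \eqref{eq-step} gives
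\begin{equation}\label{eq-had}
\sum_{j<sn}\kappa_jq_j(a)\to\log|g_s(z)/z| .
\end{equation}
Letting $z\to0$ shows that $\sum_{j<sn}\kappa_j\to\log g_s'(0)$. All of this holds for LERW too.

\subsection{Comparison with loop-erased random walk}
Fix $T$. For a function $F$ of a step, let $\langle F\rangle$ be the expected sum of $F$ over the steps $j<Tn$ with $v_j\ne o$. By Lemma~\ref{lem-cut}, $\langle F\rangle$ does not depend on $b$.

\begin{proposition}\label{prop-transfer}
We have $\Pi_T[\zeta]\le T+1/2$. If $F$ is a bounded function of the state which is continuous at states without atoms, then as $n\to\infty$,
\[\langle\kappa^\eps\zeta^\eps F\rangle\to\Pi_T[\zeta^\eps F],\qquad\langle\sW F\rangle\to\Pi_T[\zeta F],\qquad\langle|\fe|\sW\rangle\to0 .\]
\end{proposition}
\begin{proof}
We take $b=\infty$, so that $x_{j+1}=v_j$. The distance from $v_j$ to any other boundary vertex $y$ of $R_{j+1}$ is $d(x_j,\pi y)+1/n$. By \eqref{eq-step}, $B_{j+1}=B_j-\sW_j+(1-|\fe_j|)/n$. Hence
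\begin{equation}\label{eq-tel}
\sum_{j_1\le j<j_2}\sW_j\le B_{j_1}-B_{j_2}+(j_2-j_1)/n .
\end{equation}
In particular $\sum_{j<Tn}\sW_j\le T+1/2$. It therefore suffices to prove convergence in probability of the sums.

For SLE, the bound \eqref{eq-tel} becomes an identity. We have $B_s=\int_0^\infty\lambda(\{d(u_s,\cdot)>r\})\,dr$. Each arc in this integral is carried by the Loewner flow as $r$ and $s$ increase together, and its harmonic measure decreases at rate $\int\fp\,d\lambda$ over the arc, per unit of capacity. New arcs enter at $r=0$ with harmonic measure $1$. Therefore
\begin{equation}\label{eq-tel2}
\int_0^s\zeta\,dt=B_0-B_s+s .
\end{equation}
With Proposition~\ref{prop-palm}, this gives the first claim.

Let $s<S$. By Proposition~\ref{prop-input}, the states up to time $s$ converge uniformly to those of SLE. By \eqref{eq-good} and \eqref{eq-had},
\[\sum_{j<sn}\kappa^\eps\zeta^\eps F\to\int_0^s\zeta^\eps F\,dt,\qquad\sum_{j<sn}|\fe|\sW\to0 .\]
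By \eqref{eq-tel} and \eqref{eq-tel2}, the nonnegative sum $\sum_{j<sn}(\sW-\kappa^\eps\zeta^\eps)$ has limit superior at most $\int_0^s(\zeta-\zeta^\eps)\,dt$. Letting $\eps\to0$ gives $\sum_{j<sn}\sW F\to\int_0^s\zeta F\,dt$.

By \eqref{eq-tel}, the later steps contribute at most a constant times $B_s+S-s+o(1)$. This tends to $0$ as $s\uparrow S$, because by the Beurling estimate harmonic measure concentrates on the last part of the curve. Proposition~\ref{prop-palm} identifies the expectations of the limits.
\end{proof}

\subsection{The energy balance}
\begin{proposition}\label{prop-balance}
Let $s<s'$ be regular and $z\in\D\setminus\{0\}$. Almost surely on $\{s'<S,\ z\in D_{s'}\}$,
\[\log\Big|\frac{g_{s'}(z)}{g_s(z)}\Big|\ge c_0\int_s^{s'}\!\int_\T P(g_r(z),u)\,V_{\phi_r}(du)\,dr .\]
\end{proposition}
\begin{proof}
Fix $T>s'$ and a cutoff $\rho$. We may restrict to the event that $|g_{s'}(z)|$ is bounded by a constant less than $1$. Let $a$ be a vertex nearest to $z$. Sums are over $sn\le j<s'n$. Call a quantity \emph{negligible} if it tends to $0$ in probability as $n\to\infty$, then $\eps\to0$, then $N\to\infty$ along the sequence of Lemma~\ref{lem-lln}. Define
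\[U^a(y)=\int k_N(d(y,y'))\,\omega^a(dy'),\qquad \cE^a=\int U^a\,d\omega ,\]
and
\[\fs^a=-2\iint k_N'(d(y,y'))\,\one_{x\in[y,y']}\,\omega^a(dy)\,\omega(dy').\]

\noindent\textbf{Step 1: The change in energy.}
A step changes the two harmonic measures as in \eqref{eq-step}. It also adds $2/n$ to the length of each arc with $x$ in its interior. Expanding the bilinear form,
\begin{equation}\label{eq-energy}
\cE^a_{j+1}-\cE^a_j=q(a)\int(U^o(x)-U^o)\,d\fe+\int(U^a(x)-U^a)\,d\fe-\frac{\fs^a}n+O_N\Big(|\fe|\sW+\frac{|\fe|+\omega(x)}n+\frac1{n^2}\Big).
\end{equation}
The error $|\fe|\sW$ bounds the term quadratic in $\fe$, since $k_N$ is Lipschitz. The next error accounts for pairs with a point in $\pi^{-1}(x)$, and for replacing $\omega'$ by $\omega$ in $\fs^a$. The errors have a negligible sum, by Proposition~\ref{prop-transfer} and because the atoms of $\omega$ tend to $0$ by Lemma~\ref{lem-cut} and Proposition~\ref{prop-input}.

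Multiply \eqref{eq-energy} by $\rho_j$ and sum by parts. We have $|\rho_{j+1}-\rho_j|\le C(\sW_j+1/n)$ and $\cE^a\le C\cE^o$. So the left side is bounded by a constant times the two endpoint values of $\cE^o$ plus $\sum(\sW_j+1/n)\cE^o_{j+1}$. Since $\cE^o_{j+1}\le\cE^o_j+O_N(|\fe_j|+1/n)$, the mean of the last sum has limit superior at most
\[\Pi_T[\zeta\cE^o]+\E\int_0^{T\wedge S}\cE^o\,dr .\]
Now $\cE^o\le1$, and $\cE^o\to0$ as $N\to\infty$ at every state without atoms. So the left side is negligible.

\medskip\noindent\textbf{Step 2: The transport terms.}
In the first two terms of \eqref{eq-energy}, replace $\fe$ by the smaller measure $\kappa^\eps\fp(\theta)\one_{|\theta|>\eps}\,\omega$. The functions $U^o,U^a$ are Lipschitz, so this costs $O_N(\sW-\kappa^\eps\zeta^\eps)$. The sum of these costs is negligible by Proposition~\ref{prop-transfer}.

By Lemma~\ref{lem-pot}(c), $\omega^a=(\chi(\theta)+o(1))\,\omega$, where $\chi$ is a Poisson kernel with bounded Lipschitz norm and $\chi(0)=q(a)+o(1)$. So the two terms become
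\[\kappa^\eps\big(q(a)\Psi^\eps_N[1]+\Psi^\eps_N[\chi]+o(1)\big)=2c_1\kappa^\eps q(a)+O(\kappa^\eps\Upsilon^\eps)+o(\kappa),\qquad \Upsilon^\eps:=\sup_\chi|\Psi^\eps_N[\chi]-c_1\chi(0)| .\]
Proposition~\ref{prop-transfer} with $F=\rho\Upsilon^\eps/\zeta^\eps$ gives
\[\langle\rho\kappa^\eps\Upsilon^\eps\rangle\to\Pi_T[\rho\Upsilon^\eps]\le\Pi_T[\rho\Upsilon^0]+C_N\Pi_T[\zeta-\zeta^\eps].\]
This is negligible by Lemma~\ref{lem-lln}. So the transport terms sum to $2c_1\sum\rho\kappa^\eps q(a)$, up to a negligible error.

\medskip\noindent\textbf{Step 3: The insertion term.}
Let $\bar\fs^a$ be the average of $\fs^a$ over $x\sim\omega$. For DLA, the variables $\rho_j(\fs^a_j-\bar\fs^a_j)$ are bounded martingale differences, so their sum is $o(n)$ in probability. This is the only place where the resampling of $x$ is used.

For general $b_n$, we first replace each variable by its value at the start of its block of $b_n$ steps. During a block, distances change by $O(b_n/n)$. The harmonic measures change in total variation by at most a constant times the current $\omega$-mass within $b_n$ edges of $x_j$. The average over $j$ of the mean of this mass tends to $0$, by Lemma~\ref{lem-cut} and Proposition~\ref{prop-input}. After the replacement, the block sums divided by $n$ are martingale differences with total variance $O_N(b_n/n)$.

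By Lemma~\ref{lem-limit} and bounded convergence,
\[\frac1n\sum\rho_j\bar\fs^a_j\to\int_s^{s'}\rho\,\Sigma_N[P(g_r(z),\cdot)]\,dr .\]
Combining Steps 1--3 with Lemma~\ref{lem-lln}, we find that
\begin{equation}\label{eq-bal}
2c_1\sum\rho_j\kappa^\eps_jq_j(a)-c_2\int_s^{s'}\rho\,V_{\phi_r}\big(P(g_r(z),\cdot)\big)\,dr\quad\text{is negligible.}
\end{equation}

\noindent\textbf{Step 4: The constant.}
Repeat the argument for LERW with $a=o$, summing over all steps in $\langle\cdot\rangle$, and take expectations. Now $q=\chi=1$ exactly, and all errors in Steps 1 and 2 were bounded in mean. Step 3 is replaced by $\E[\fs^o_j\mid R_j]=\bar\fs^o_j$. If the walk ends before time $T$, the final endpoint term vanishes with probability tending to $1$, since $\Gamma\le2B$ and $B$ is then small by the proof of Proposition~\ref{prop-transfer}. We obtain
\[2c_1\Pi_T[\rho]=c_2\,\E\int_0^{T\wedge S}\rho\,V_{\phi_r}(\T)\,dr=\frac{c_2}{c_0}\,\Pi_T[\rho].\]
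Since $\Pi_T[\rho]\le C\Pi_T[\zeta]<\infty$, it follows that $c_2=2c_1c_0$, and in particular $c_1>0$.

Finally $\rho\kappa^\eps\le\kappa$, so \eqref{eq-had} and \eqref{eq-bal} give the proposition with a factor $\rho$ in the integral. Let $\rho$ increase to $\one_{\Gamma>0}$, which equals $1$ at almost every time.
\end{proof}

\section{The QLE equation}\label{sec-eq}
\begin{proposition}\label{prop-all}
If $b_n=o(n)$, then every subsequential limit of $b_n$-DLA satisfies (i)--(iii).
\end{proposition}
\begin{proof}
By continuity in $z$ and right-continuity in time, Proposition~\ref{prop-balance} holds a.s.\ for all $s<s'<S$ and all $z\in D_{s'}\setminus\{0\}$. Let $I_s=\int_{D_s}\log(1/|g_s|)\,dA_\phi$, which equals $I(\phi_s)$ at regular times. Since $A_\phi(K_{s'})=0$, integrating against $A_\phi$ gives
\begin{equation}\label{eq-ineq}
I_s-I_{s'}\ge c_0\int_s^{s'}\!\int_\T J(\phi_r,u)\,V_{\phi_r}(du)\,dr .
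\end{equation}
As $I_s$ is nonincreasing and nonnegative, this implies
\[1-e^{-I(\phi)}\ge c_0\int_0^Se^{-I(\phi_r)}\int_\T J(\phi_r,u)\,V_{\phi_r}(du)\,dr .\]
Equality holds only if \eqref{eq-ineq} is always an equality and $I_s\to0$ as $s\uparrow S$.

The expectations of both sides depend only on the laws of the fields at single times. By Lemma~\ref{lem-limit} they are the same as for SLE, for which they agree by \eqref{eq-I} and Proposition~\ref{prop-palm}. So equality holds a.s. Hence Proposition~\ref{prop-balance} is an equality for $A_\phi$-a.e.\ $z$, and by continuity for all $z$. Since $P(z,u)=\mathrm{Re}\frac{u+z}{u-z}$ and $g_s'(0)>0$, we get
\[\log\frac{g_s(z)}z=c_0\int_0^s\!\int_\T\frac{u+g_r(z)}{u-g_r(z)}\,V_{\phi_r}(du)\,dr .\]
This is \eqref{eq-qle}. In particular $D_s$ is Carath\'eodory continuous, so every time is regular and (i) follows. Also $I_s\to0$ forces $g_s'(0)\to\infty$.

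Since $A_\phi(K_s)=0$, the set $K_s$ has empty interior and equals $\partial D_s$. If a sequence of domains converges to $D_s$ in the Carath\'eodory sense, then every Hausdorff limit of their complements avoids $D_s$ and contains $\partial D_s$. It therefore equals $K_s$. This gives the continuity in (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Take $b_n=1$. By Lemma~\ref{lem-pot}(a) we may use our drawings in place of the Tutte embedding. The last paragraph of the previous proof shows that $K^n_s\to K_s$. The convergence is locally uniform because the clusters increase and the limit is continuous.

For continuous $f$ on $\overline\D$, the variables $f(x_j)-\int f\,d\omega_{R_j}$ are bounded martingale differences, where boundary vertices are placed at their positions in $M^n$. The edges $(x_j,v_j)$ are uniformly short. For $j=\lfloor rn\rfloor$, the measure $\omega_{R_j}$ converges to $\omega_r$, by the coupling in Lemma~\ref{lem-slit}. Hence $\mu^n_s\to\int_0^s\omega_r\,dr$.
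\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-qle}]
For the parameters $(2,1)$, the $\delta$-QLE of \cite[Definition 4.1]{AM} starts from $P_1$. It repeatedly samples a point from harmonic measure and grows radial $\SLE_2$ from it for quantum length $\delta$. This is the limit of $\lfloor\delta n\rfloor$-DLA, by induction over blocks. Indeed, given the past, the next LERW converges to $\SLE_2$ by Lemmas~\ref{lem-slit} and~\ref{lem-lerw}. Its parametrization converges to quantum length by Proposition~\ref{prop-input} applied to the cut map.

A quantum natural time QLE$(2,1)$ is a limit in law of $\delta_i$-QLE for some $\delta_i\to0$. The field, the duration and the domains at rational times converge, and the limit is right-continuous \cite[Section 5]{AM}. If $n_i\to\infty$ fast enough, then $\lfloor\delta_in_i\rfloor$-DLA on $M^{n_i}$ has the same limit. Now apply Proposition~\ref{prop-all}.
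\end{proof}

\section{Dimension of the mass measure}\label{sec-dim}
\begin{proof}[Proof of Theorem~\ref{thm-dim}]
It suffices to treat rational $s<S$. Fix a small $\delta>0$ and write $f_r=g_r^{-1}$. For dyadic $\eps$ and $u\in\T$, put $z=(1-\eps)u$. Say that $(r,u)$ is \emph{good} at scale $\eps$ if
\begin{gather*}
\eps^\delta\le|f_r'(z)|\le\eps^{-\delta},\qquad|f_r(u)-f_r(z)|\le\eps^{1-\delta},\qquad V_{\phi_r}(B(u,\eps))\ge\eps^{3/2+\delta},\\
\eps^{3+\delta}\le A_{\phi_r}(B(z,\eps/4))\le A_{\phi_r}(B(z,\eps/2))\le\eps^{3-\delta}.
\end{gather*}
Almost every $(r,u)$ is good at all small scales. For the first two conditions this is Makarov's theorem \cite{Mak}. For the others, use (i), Borel--Cantelli and moments of small order of either sign. The relevant bounds are \eqref{eq-mom} and
\begin{equation}\label{eq-whit}
\E[A_h(B(z,\eps/2))^p]\asymp\eps^{3p-2p^2},\qquad p<1,
\end{equation}
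which also holds with any smaller fixed multiple of $\eps$ as the radius.

The measure $\mu_s$ is the image of $dr\,\lambda(du)$ on $[0,s]\times\T$ under $(r,u)\mapsto f_r(u)$. Let $\mu^*$ be the part coming from pairs which are good at all scales below some $\eps_0$. It increases to $\mu_s$ as $\eps_0\to0$. For a good pair at scale $\eps$, let $O=f_r(B(z,\eps/4))$. By Koebe distortion, $O$ has Lebesgue measure at least $c\eps^{2+2\delta}$ and lies within $C\eps^{1-\delta}$ of $f_r(u)$.

\medskip\noindent\textbf{Step 1: Lower bound.}
If $w\in O$, then the conformal radius of $D_r$ at $w$ lies in $[c\eps^{1+\delta},C\eps^{1-\delta}]$. By \eqref{eq-qle}, its logarithm decreases at rate
\[c_0\int P(g_r(w),u')^2\,V_{\phi_r}(du')\ge c\,\eps^{-2}\eps^{3/2+\delta}.\]
The conformal radius is monotone, so each $w$ belongs to such sets for a total time at most $C\eps^{1/2-\delta}\log(1/\eps)$.

Fix a ball of radius $\eps$. At time $r$, consider the good $u$ with $f_r(u)$ in this ball. By passing to a maximal $2\eps$-separated subset, their $\lambda$-measure is at most $C\eps^{-1-2\delta}$ times the Lebesgue measure of the union of their sets $O$. All these sets lie in one ball of radius $C\eps^{1-\delta}$. By Fubini's theorem, the $\mu^*$-mass of the original ball is at most
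\[C\eps^{-1-2\delta}\cdot\eps^{2-2\delta}\cdot\eps^{1/2-\delta}\log(1/\eps)=C\eps^{3/2-5\delta}\log(1/\eps).\]
Letting $\eps_0\to0$ and $\delta\to0$, we see that $\mu_s$ vanishes on sets of dimension less than $3/2$.

\medskip\noindent\textbf{Step 2: Upper bound.}
Tile $\D$ by Whitney squares $\square$ whose size is a small fixed multiple of their distance to $\T$. Let $p=1/2+\delta$. Since $3p-2p^2>1$, \eqref{eq-whit} gives $\sum_\square A_{\phi_s}(\square)^p<\infty$ a.s.

Let $w\in O\cap D_s$, where $O$ comes from a good pair with $r\le s$. Since $D_s\subset D_r$, Koebe distortion shows that the square containing $g_s(w)$ is mapped by $f_s$ into $f_r(B(z,\eps/2))$. So this square has quantum area at most $\eps^{3-\delta}$. As $A_\phi(K_s)=0$, the union of all the sets $O$ at scale $\eps$ has quantum area at most
\[\eps^{(3-\delta)(1-p)}\sum_\square A_{\phi_s}(\square)^p\le C\eps^{3/2-4\delta}.\]
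Each $O$ has quantum area at least $\eps^{3+\delta}$, so a maximal disjoint family of them has at most $C\eps^{-3/2-5\delta}$ members. Every good point $f_r(u)$ is within $C\eps^{1-\delta}$ of one of them. Thus $\mu^*$ is carried by a set of dimension at most $(3/2+5\delta)/(1-\delta)$. Let $\eps_0\to0$ and then $\delta\to0$.
\end{proof}

\section{Open problems}\label{sec-open}
The main remaining question is uniqueness.

\begin{question}
Do properties (i)--(iii) determine the law of $(\phi,S,K)$?
\end{question}
By Theorems~\ref{thm-main} and~\ref{thm-qle}, a positive answer would show that DLA and $\delta$-QLE$(2,1)$ converge, without subsequences, to the same process. A weaker question is the following.

\begin{question}
Are the clusters in Theorem~\ref{thm-main} local sets of $\phi$?
\end{question}

The measure $\mu_s$ only sees points where the field has zero thickness, so the cluster may be larger than Theorem~\ref{thm-dim} detects.

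\begin{question}
Is $\dim K_s>3/2$, and what is its value?
\end{question}

\end{document}
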